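\documentclass[a4paper,twoside,11pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Model hypersurfaces and compact quotients]{Model CR hypersurfaces and bounded domains with compact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

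\begin{document}

\begin{abstract}
We consider bounded domains in $\C^N$ that have a cocompact automorphism group and whose boundary is smooth near one point. Nothing is assumed about the rest of the boundary. We prove that such a domain is biholomorphic to the domain bounded by an analytic continuation of a single weighted homogeneous model of its boundary. If the domain has a compact quotient by a discrete group, then it splits off an irreducible bounded symmetric domain. It follows that a bounded domain with a compact quotient and one finitely nondegenerate boundary point is an irreducible bounded symmetric domain. This extends the Wong--Rosay characterization of the ball among domains with compact quotients to irreducible symmetric domains of every rank. In $\C^4$, exactly one of the $2$-nondegenerate models occurs on the boundary of a domain with a compact quotient.
\end{abstract}

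\maketitle
\tableofcontents

\section{Introduction}

A smooth pseudoconvex hypersurface in $\C^N$ whose Levi form has constant rank $s$ is foliated by complex manifolds of dimension $r=N-1-s$. Around each of its points there are holomorphic coordinates $(w,z,\zeta)\in\C\times\C^s\times\C^r$, with weights $2$, $1$, and $0$, in which its defining equation differs from
\begin{equation}\label{model}
\Re(w)=Q_{\bS(\zeta)}(z)
\end{equation}
only by terms of weight greater than $2$. Here $\bS$ is a holomorphic map into the Siegel disc $\mathfrak{D}_s$ of symmetric $s\times s$ matrices with operator norm less than $1$, and
\begin{equation}\label{Q}
Q_{\bS}(z)=\overline{z}^T(\Id-\bS\overline{\bS})^{-1}z+\Re\left(\overline{z}^T(\Id-\bS\overline{\bS})^{-1}\bS\overline{z}\right).
\end{equation}
We call \eqref{model} the \emph{model} of the hypersurface at the point. These models were constructed for real analytic hypersurfaces by Gregorovi\v{c}, Kol\'a\v{r}, and Sykes \cite{GKS}. Gregorovi\v{c} and Sykes \cite{GS} classified the $2$-nondegenerate ones in $\C^4$, which depend on two arbitrary holomorphic functions. The purpose of this article is to determine what one such model says about a domain that the hypersurface bounds.

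For $r=0$ the model is the sphere, and the answer is the theorem of Wong and Rosay \cite{Wong,Rosay}: a bounded domain with an automorphism orbit accumulating at a strongly pseudoconvex point is a ball. In particular, one strongly pseudoconvex boundary point characterizes the ball among domains with compact quotients. The other bounded symmetric domains have no such points. If $D$ is an irreducible bounded symmetric domain of rank at least $2$ in its Harish-Chandra realization, then the open stratum $\partial_1D$ of its boundary is a $2$-nondegenerate hypersurface \cite{KZ}, and these hypersurfaces are the classical examples in Levi degenerate CR geometry.

Let us fix some terminology for a bounded domain $\Omega\subset\C^N$. We call $\Aut(\Omega)$ \emph{cocompact} if the translates of some compact set cover $\Omega$. We say that $\Omega$ has a \emph{compact quotient} if a discrete subgroup of $\Aut(\Omega)$, possibly with torsion, has this property. A point $p\in\partial\Omega$ is \emph{smooth} if, near $p$, we have $\Omega=\{\rho>0\}$ for a $C^\infty$ function $\rho$ with $d\rho\neq0$. Finite nondegeneracy means $k$-nondegeneracy for some $k$, and is recalled in Section \ref{sec products}. Our main result is the following.

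\begin{theorem}\label{main theorem}
Let $\Omega\subset\C^N$ be a bounded domain with a compact quotient. If $\partial\Omega$ has one smooth, finitely nondegenerate point, then $\Omega$ is biholomorphic to an irreducible bounded symmetric domain.
\end{theorem}

Every irreducible bounded symmetric domain satisfies these hypotheses, by \cite{Borel} and \cite{KZ}, so the theorem characterizes this class up to biholomorphism. Products with a disc show that the nondegeneracy cannot be omitted.

We derive Theorem \ref{main theorem} from two results that require no nondegeneracy. For a connected complex manifold $L$ and a holomorphic map $\bS:L\to\mathfrak{D}_s$, define the \emph{model domain}
\[
\cM(L,\bS)=\left\{(w,z,t)\in\C\times\C^s\times L\,\middle|\,\Re(w)>Q_{\bS(t)}(z)\right\}.
\]
It is a Siegel domain of the third kind \cite{PS} over $L$.

\begin{theorem}\label{uniformization}
Let $\Omega\subset\C^N$ be a bounded domain with cocompact automorphism group. Let $p$ be a smooth boundary point near which the Levi form has constant rank, and let \eqref{model} be the model at $p$. Then $\Omega$ has an $r$-dimensional holomorphic retract $L$, containing a neighborhood of $0\in\C^r$ as a coordinate chart, such that $\bS$ extends to a holomorphic map $L\to\mathfrak{D}_s$ and
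\[
\Omega\cong\cM(L,\bS).
\]
\end{theorem}

\begin{theorem}\label{splitting}
In the setting of Theorem \ref{uniformization}, suppose that $\Aut(\Omega)$ is unimodular, which holds if $\Omega$ has a compact quotient. Then $\Omega\cong D\times\Omega'$, where $D$ is an irreducible bounded symmetric domain of positive dimension and $\Omega'$ is a complex manifold, possibly a point. The model at $p$ is locally equivalent to $\partial_1D\times\Omega'$.
\end{theorem}

Pseudoconvexity is automatic in these theorems, and the Levi rank is locally constant on a dense open subset of the smooth points. So both theorems apply as soon as $\partial\Omega$ has any smooth point. For example, a domain whose automorphism group is discrete and cocompact, such as the universal cover of a Kodaira fibration \cite{Shabat}, has nowhere smooth boundary in every bounded realization.

The irreducible bounded symmetric domains of dimension at most $4$ are the balls $\mathbb{B}^n$ and the Lie balls $D_{IV}^3$ and $D_{IV}^4$, which are tubes over light cones. Table \ref{table} records what Theorem \ref{splitting} therefore gives in $\C^4$. Of the infinite-dimensional moduli space in \cite{GS}, only Type V.A appears.

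\begin{table}[tbp]
\renewcommand{\arraystretch}{1.9}
\begin{tabular}{|c|l|c|}
\hline
Levi rank & Model at $p$ & $\Omega$\\\hline\hline
3 & $\Re(w)=|z_1|^2+|z_2|^2+|z_3|^2$ & $\mathbb{B}^4$\\\hline
2 & $\Re(w)=\frac{|z_1|^2+|z_2|^2+2\Re(\zeta\overline{z_1}\,\overline{z_2})}{1-|\zeta|^2}$\quad (Type V.A) & $D_{IV}^4$\\\hline
2 & $\Re(w)=|z_1|^2+|z_2|^2$ & $\mathbb{B}^3\times\Omega'$\\\hline
1 & $\Re(w)=\frac{|z_1|^2+\Re(\zeta_1\overline{z_1}^2)}{1-|\zeta_1|^2}$ & $D_{IV}^3\times\Omega'$\\\hline
1 & $\Re(w)=|z_1|^2$ & $\mathbb{B}^2\times\Omega'$\\\hline
0 & $\Re(w)=0$ & $\mathbb{B}^1\times\Omega'$\\\hline
\end{tabular}
\medskip
\caption{Models at points of locally constant Levi rank on boundaries of domains $\Omega\subset\C^4$ with compact quotients.}\label{table}
\end{table}

Earlier theorems that reach symmetric domains of higher rank impose a condition on the whole domain. A domain with a compact quotient is symmetric if it is a Siegel domain (Vey \cite{Vey}), if it is convex (Frankel \cite{Frankel89}), or if it is semialgebraic (the recent preprint \cite{OpenAI}, which answers a question of Koll\'ar and Pardon \cite{KP}). Boundaries that are globally $C^{1,1}$ or piecewise smooth are treated in \cite{Zimmer,PuWang}. The local theorems of \cite{Rosay,Sukhov} concern strictly pseudoconvex points. Closest to Theorem \ref{uniformization} are the results of Kim and of Fu and Wong on Levi-flat points, that is, on the case $s=0$, which assume convexity or a globally piecewise Levi-flat boundary; see \cite{Kim,FuWong} and \cite[Section 6]{IK}.

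The reason for such global hypotheses is that the scaling method \cite{Pinchuk,Frankel89} does not expand the leaves of the Levi foliation, and a leaf may run out of the part of the boundary about which anything is known. For $r>0$, scaling therefore identifies only an open subset of $\Omega$ with a piece of a model domain. Our main task is to continue this identification to all of $\Omega$.

In Section \ref{sec models}, we describe the symmetries of model domains and construct the model of a smooth hypersurface. In Section \ref{sec uniformization}, we prove Theorem \ref{uniformization}. We choose a scaling limit from a minimal set of a group action, and use Fatou's theorem to extend a family of locally defined retractions to $\Omega$. Fatou's theorem was combined with recurrence in the work of Mok \cite{Mok} and Mok--Wong \cite{MokWong} on bounded holomorphic functions, where the domain is symmetric from the outset.

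In Section \ref{sec symmetries}, we compute the symmetry algebra of the model domain by the grading method of Kaup--Matsushima--Ochiai \cite{KMO} and Vey \cite{Vey}, and prove Theorem \ref{splitting}. For universal covers of compact manifolds, the existence of a symmetric factor also follows from Theorem \ref{uniformization} and the Nadel--Frankel theorem \cite{Nadel,Frankel95}. The direct argument allows torsion and identifies the model. Lastly, Section \ref{sec products} shows that finite nondegeneracy excludes products, which completes the proof of Theorem \ref{main theorem}.

\section{Model domains and adapted coordinates}\label{sec models}

For $\bS\in\mathfrak{D}_s$, the real linear map $a\mapsto z=a-\bS\overline{a}$ of $\C^s$ has the inverse $a=(\Id-\bS\overline{\bS})^{-1}(z+\bS\overline{z})$. So \eqref{Q} is the unique real quadratic form satisfying
\begin{equation}\label{gradient}
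\frac{\partial Q_{\bS}}{\partial z}(a-\bS\overline{a})=\overline{a}\qquad\forall\,a\in\C^s.
\end{equation}
Euler's identity gives $Q_{\bS}(z)=|a|^2-\Re(\overline{a}^T\bS\overline{a})\geq\frac12|z|^2$.

By \eqref{gradient}, for $a\in\C^s$, $u\in\R$, and $\lambda>0$, the maps
\begin{align*}
n_{a,u}(w,z,t)&=\left(w+2\overline{a}^Tz+\overline{a}^T(a-\bS(t)\overline{a})+iu,\ z+a-\bS(t)\overline{a},\ t\right),\\
\delta_\lambda(w,z,t)&=(\lambda^2w,\lambda z,t)
\end{align*}
are automorphisms of $\cM(L,\bS)$. They satisfy
\[
n_{a,u}n_{b,v}=n_{a+b,\,u+v+2\Im(\overline{a}^Tb)}\qquad\mbox{and}\qquad\delta_\lambda n_{a,u}\delta_\lambda^{-1}=n_{\lambda a,\lambda^2u}.
\]
Thus $H=\{n_{a,u}\}$ is a Heisenberg group, and $P=\{n_{a,u}\delta_\lambda\}$ is a Lie group of dimension $2s+2$ that does not depend on $\bS$. Every nontrivial one-parameter subgroup of $P$ is unbounded.

Each fiber of $\cM(L,\bS)\to L$ becomes the unbounded ball $\{\Re(w)>|z|^2\}$ after a linear change of $z$ and the subtraction of a holomorphic quadratic form from $w$. The group $P$ acts simply transitively on the fiber, and $H$ acts simply transitively on its boundary. So
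\begin{equation}\label{trivialization}
P\times L\to\cM(L,\bS),\qquad(h,t)\mapsto h(1,0,t)
\end{equation}
is a diffeomorphism that is holomorphic in $t$. It induces a left-invariant complex structure on each $P\times\{t\}$.

Let $\mathfrak{p}$ be the Lie algebra of left-invariant vector fields on $P$. Differentiating \eqref{trivialization} at the identity in the coordinates $(a,u,\lambda)$, we find that the $(0,1)$ bundle of $\cM(L,\bS)$ is $\Lambda(\bS(t))\oplus T^{0,1}L$, where
\begin{equation}\label{Lambda}
\Lambda(\bS)=\mathrm{span}\Big\{\partial_\lambda+2i\partial_u,\ \partial_{\overline{a}_j}+\sum_k\bS_{kj}\partial_{a_k}\ (1\leq j\leq s)\Big\}\subset\C\mathfrak{p}.
\end{equation}
We use this notation for every symmetric matrix $\bS$. If $\|\bS\|=1$, then the Takagi factorization gives $a\neq0$ with $a=\bS\overline{a}$, so $\Lambda(\bS)$ contains a nonzero real vector.

The next proposition constructs the model. The expansion \eqref{expansion} is due to \cite{GKS} for real analytic hypersurfaces. We include a proof because we need the smooth case and some uniformity. By the model at $p$ we mean \eqref{model} for any choice of coordinates as in part (1).

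\begin{proposition}\label{coordinates}
Suppose that $\partial\Omega$ is smooth and pseudoconvex with constant Levi rank $s$ near $p$. There are a neighborhood $U$ of $p$ and a defining function $\rho$ with the following properties.
\begin{enumerate}
\item In some holomorphic coordinates centered at $p$ we have $U=U_0\times B$, with $B$ a ball in $\C^r$, and
\begin{equation}\label{expansion}
\rho=\Re(w)-Q_{\bS(\zeta)}(z)+O\left(|w|^2+|w||z|+|z|^3\right)
\end{equation}
for a holomorphic map $\bS:B\to\mathfrak{D}_s$. Moreover, $\Re(w)>\frac14|z|^2$ on $\Omega\cap U$.
\item For every $q\in\partial\Omega$ close to $p$, there is a holomorphic function $w_q$ on $U$ with $|w_q|\leq1$, $w_q(q)=0$, $dw_q(q)=2\partial\rho(q)$, and $\Re(w_q)>0$ on $\Omega\cap U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M$ be the boundary near $p$, and let $\theta=i\partial\rho|_{TM}$. The Levi kernel is the Cauchy characteristic distribution of $\ker\theta$. So it is integrable with complex leaves, and $\ker\theta$ descends to the local leaf space. After multiplying $\rho$ by a positive function, $\theta$ itself descends. Then $d\theta(\overline{V},\cdot)=0$ for every $(0,1)$ vector $\overline{V}$ tangent to a leaf. The differentials of the $N$ holomorphic coordinates are linearly independent on $M$, so this says that the coefficients of $\partial\rho$ are holomorphic along the leaves.

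Choose affine coordinates $(x_0,\dots,x_s,\zeta)$ centered at $p$ in which the leaf through $p$ is tangent to $\{x=0\}$ and $\rho_{x_0}(p)\neq0$. The leaf through $q$ is a graph $x=\psi^q(\zeta)$ over a fixed ball. Set
\[
w=2\sum_{j=0}^s\rho_{x_j}(\psi^q(\zeta),\zeta)\,(x_j-\psi^q_j(\zeta)),\qquad z_j=x_j-\psi^q_j(\zeta)\quad(1\leq j\leq s).
\]
With $\zeta$, these are holomorphic coordinates depending smoothly on $q$. Taylor's formula in $x$ gives, uniformly in $q$,
\begin{equation}\label{preliminary}
\rho=\Re(w)-Q(z,\zeta)+O\left(|w|^2+|w||z|+|z|^3\right),
\end{equation}
where $Q$ is smooth and is a real quadratic form in $z$. For $q=p$ and $\zeta=0$, its Hermitian part is the nondegenerate part of the Levi form, which is positive definite. After one linear change of $z$ and the subtraction of one quadratic form from $w$, we have $Q(z,0)=|z|^2$ for $q=p$. Thus $Q\geq\frac12|z|^2$ for $q$ near $p$ and small $\zeta$.

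It follows that $\Re(w)+C|w|^2>\frac13|z|^2$ on $\Omega\cap U$ for a small $U$ and a constant $C$. Replacing $w$ by $w/(1+Cw)$ preserves \eqref{preliminary} and, after shrinking $U$, gives $\Re(w)>\frac14|z|^2$ on $\Omega\cap U$. This proves (2). For (1), we take $q=p$ and normalize $Q$ as follows before making this last substitution.

As $\lambda\to0$, the functions $\lambda^{-2}\rho\circ\delta_\lambda$ converge smoothly to $\Re(w)-Q$. So the complex Hessian of $Q$ in $(z,\zeta)$ has rank at most $s$, while its $z\overline{z}$ block is invertible. The kernel of the closed form $\omega=\overline{\partial}\partial Q$ is therefore an integrable complex distribution transverse to the slices $\zeta=\mathrm{const}$. The lifts of the $\partial_{\zeta_\alpha}$ to this distribution have $z$-components that are real linear in $z$. So its leaves are graphs $z=\ell_a(\zeta)$ that are holomorphic in $\zeta$ and real linear in $a=\ell_a(0)$. After a linear change of $z$ depending holomorphically on $\zeta$, we have
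\[
\ell_a=a-\bS(\zeta)\overline{a},\qquad\bS(0)=0.
\]

The functions $\partial Q/\partial z_j$ are holomorphic along the leaves, so $\frac{\partial Q}{\partial z}(\ell_a)=C_1a+C_2\overline{a}$ with holomorphic matrices $C_1(\zeta)$ and $C_2(\zeta)$. Transport along the leaves preserves $\omega$, which means that
\[
\sum_j(C_1\,da+C_2\,d\overline{a})_j\wedge(da-\bS\,d\overline{a})_j=\sum_jd\overline{a}_j\wedge da_j
\]
for each $\zeta$. Hence $C_1$ is symmetric, and replacing $w$ by $w-z^TC_1z$ makes $C_1=0$. The same identity now shows that $C_2=\Id$ and $\bS^T=\bS$. So $Q=Q_{\bS(\zeta)}$ by \eqref{gradient}.
\end{proof}

\section{Uniformization by model domains}\label{sec uniformization}

This section contains the proof of Theorem \ref{uniformization}. Let $G=\Aut(\Omega)$, and fix a compact set $K_0$ with $GK_0=\Omega$. Let $\mathcal{B}$ be the set of holomorphic functions on $\Omega$ with modulus at most $1$. The Carath\'eodory metric
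\[
c(x;v)=\sup_{F\in\mathcal{B}}|dF_x(v)|
\]
is continuous, positive, and $G$-invariant. Let $d$ be the associated length distance. For some $\epsilon>0$, the closed $\epsilon$-balls centered in $K_0$ are compact, and hence all closed $\epsilon$-balls are compact. So $d$ is complete, and $d$-bounded sets are relatively compact in $\Omega$.

By Cauchy's estimates, holomorphic maps into $\Omega$ are locally uniformly Lipschitz for $d$. Thus $\Omega$ is taut: a sequence of holomorphic maps from a connected manifold into $\Omega$, with values at one point in a fixed compact set, has a subsequence converging to a map into $\Omega$. The same holds for maps defined on an exhaustion of the manifold. In particular, $\Omega$ is pseudoconvex \cite{Wu}. Convergence of maps will always mean locally uniform convergence.

Take $U$, $B$, and $\bS$ from Proposition \ref{coordinates}, and write
\[
\cM=\cM(B,\bS),\qquad o=(1,0,0)\in\cM,\qquad\mathcal{E}=\left\{\Re(w)>\tfrac14|z|^2\right\}\times B.
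\]
The domain $\mathcal{E}$ is taut, is invariant under the dilations $\delta_\lambda$, and contains both $\cM$ and $\Omega\cap U$. Define $\iota:\cM\to U$ by $\iota(w,z,\zeta)=(0,0,\zeta)$.

\begin{definition}\label{chart}
A holomorphic map $g:\cM\to\Omega$ is a \emph{model chart} if there is a holomorphic map $\phi:\Omega\to\C^N$ with image in $\overline{\Omega}$ such that $\phi\circ g=\iota$ and $g$ is a biholomorphism onto a connected component of $\phi^{-1}(U)$.
\end{definition}

If $g$ is a model chart, then so is $\gamma gh$ for $\gamma\in G$ and $h\in P$, with $\phi\gamma^{-1}$ in place of $\phi$. We call a set of model charts \emph{invariant} if it is preserved by these substitutions. Note also that
\begin{equation}\label{proper orbit}
P\to\Omega,\quad h\mapsto g(h(o))\quad\mbox{is proper},
\end{equation}
because it is a homeomorphism onto the closed subset $g(\cM)\cap\phi^{-1}(p)$ of $\Omega$.

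The proof has three steps, which we state now and prove in Subsections \ref{sub charts}, \ref{sub fatou}, and \ref{sub retractions}.

\begin{proposition}\label{minimal}
There is a nonempty invariant set $\mathcal{G}$ of model charts that is closed in the space of holomorphic maps $\cM\to\Omega$ and has no proper nonempty closed invariant subset.
\end{proposition}

\begin{proposition}\label{extension}
For all $g,g'\in\mathcal{G}$ and $F\in\mathcal{B}$, there is $\widetilde{F}\in\mathcal{B}$ such that
\[
\widetilde{F}(g(w,z,\zeta))=F(g'(1,0,\zeta))\qquad\forall\,(w,z,\zeta)\in\cM.
\]
\end{proposition}

\begin{proposition}\label{retractions}
Fix $g\in\mathcal{G}$. For every $h\in P$, there is a holomorphic map $\Psi_h:\Omega\to\Omega$ such that
\begin{equation}\label{Psi}
\Psi_h(g(w,z,\zeta))=g(h(1,0,\zeta))\qquad\forall\,(w,z,\zeta)\in\cM.
\end{equation}
These maps depend continuously on $h$ and satisfy $\Psi_h\circ\Psi_{h'}=\Psi_h$.
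\end{proposition}

\subsection{Limits of model charts}\label{sub charts}

One lemma gives both the existence and the compactness of model charts.

\begin{lemma}\label{limit}
Let $\cM_j\subset\mathcal{E}$ be open sets such that each compact subset of $\cM$ lies in $\cM_j$ for large $j$, and each limit point in $\mathcal{E}$ of a sequence $x_j\in\cM_j$ lies in $\overline{\cM}$. Let $\phi_j:\Omega\to\C^N$ be holomorphic with image in $\overline{\Omega}$, and let $g_j$ be a biholomorphism of $\cM_j$ onto a union of components of $\phi_j^{-1}(U)$. Suppose that $\phi_j\circ g_j\to\iota$ and that $g_j(o)$ stays in a compact subset of $\Omega$. Then a subsequence of $g_j$ converges to a model chart.
\end{lemma}

\begin{proof}
Pass to a subsequence with $g_j\to g$ and $\phi_j\to\phi$. Then $\phi\circ g=\iota$. Let $W$ be the component of $\phi^{-1}(U)$ containing $g(\cM)$. For large $j$, a given connected compact neighborhood of $g(o)$ in $W$ lies in $\phi_j^{-1}(U)$ and contains $g_j(o)$, so it lies in $g_j(\cM_j)$. Since $\mathcal{E}$ is taut, a subsequence of $g_j^{-1}$ converges to a map $f:W\to\mathcal{E}$, and $f\circ g$ is the identity.

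By Hurwitz's theorem the Jacobian of $f$ has no zeros, so $f$ is open. Its image lies in $\overline{\cM}$, and hence in $\cM$. Now $g\circ f$ is the identity on the open set $g(\cM)$, and thus on $W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimal}]
Let $\lambda_j\to0$ and choose $\gamma_j\in G$ with $\gamma_j(\delta_{\lambda_j}(o))\in K_0$. By Proposition \ref{coordinates}, the lemma applies to
\[
\cM_j=\delta_{\lambda_j}^{-1}(\Omega\cap U),\qquad g_j=\gamma_j\delta_{\lambda_j},\qquad\phi_j=\gamma_j^{-1}.
\]
So model charts exist. With $\cM_j=\cM$, the lemma shows that they form a closed set, and that those with $g(o)\in K_0$ form a compact set. Every nonempty invariant set meets this compact set. So a chain of nonempty closed invariant sets has nonempty intersection, and Zorn's lemma provides $\mathcal{G}$.
\end{proof}

\subsection{Extension of bounded holomorphic functions}\label{sub fatou}

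\begin{proof}[Proof of Proposition \ref{extension}]
For $g\in\mathcal{G}$, let $\mathcal{A}_g$ be the set of holomorphic functions $f$ on $B$ for which some $\widetilde{F}\in\mathcal{B}$ satisfies $\widetilde{F}(g(w,z,\zeta))=f(\zeta)$ on $\cM$. This set is convex, and it is compact by Montel's theorem. For a fixed $f$, the set $\{g\in\mathcal{G}\,|\,f\in\mathcal{A}_g\}$ is closed, again by Montel's theorem. It is invariant because $P$ preserves $\zeta$. By minimality it is empty or all of $\mathcal{G}$. Thus $\mathcal{A}_g=\mathcal{A}$ does not depend on $g$.

Put $\Phi=F\circ g'$. We must show that $\Phi(1,0,\cdot)\in\mathcal{A}$.

For fixed $\zeta$, the fiber of $\cM$ over $\zeta$ is a ball whose boundary is parametrized by $n\mapsto n(0,0,\zeta)$ with $n\in H$. If $x$ lies in this fiber, then $n\delta_\lambda(x)$ tends to $n(0,0,\zeta)$ inside an admissible approach region as $\lambda\to0$. By Kor\'anyi's version of Fatou's theorem \cite{Koranyi}, a bounded holomorphic function on the ball has admissible limits almost everywhere. Apply this to $\Phi$ for a countable dense set of $\zeta$ and use Vitali's theorem. We find that, for almost every $n\in H$, the functions $\Phi\circ n\delta_\lambda$ converge on $\cM$ as $\lambda\to0$ to a function $f_n$ of $\zeta$ alone.

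Each such $f_n$ belongs to $\mathcal{A}$. Indeed, we can choose $\lambda_j\to0$ and $\gamma_j\in G$ such that $\gamma_jg'n\delta_{\lambda_j}$ converges to some $g''\in\mathcal{G}$ and $F\circ\gamma_j^{-1}$ converges to some $F''\in\mathcal{B}$. Then $F''\circ g''=f_n$.

By Fubini's theorem, for almost every $a\in\C^s$ the function $f_{n_{a,u}}$ is defined for almost every $u$. We have
\[
n_{a,u}\delta_\lambda(1,0,\zeta)=n_{a,0}(\lambda^2+iu,0,\zeta).
\]
So the numbers $f_{n_{a,u}}(\zeta)$ are the boundary values of the bounded holomorphic function $\tau\mapsto\Phi(n_{a,0}(\tau,0,\zeta))$ on the right half-plane. The Poisson formula gives
\[
\Phi(n_{a,0}(1,0,\zeta))=\frac1\pi\int_{\R}f_{n_{a,u}}(\zeta)\,\frac{du}{1+u^2}.
\]
This function of $\zeta$ lies in $\mathcal{A}$, since $\mathcal{A}$ is compact and convex. Letting $a\to0$ completes the proof.
\end{proof}

\subsection{A family of retractions}\label{sub retractions}

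\begin{proof}[Proof of Proposition \ref{retractions}]
Apply Proposition \ref{extension} with $g'=gh$ to suitable multiples of the coordinate functions of $\C^N$. This gives a holomorphic map $\Psi_h:\Omega\to\C^N$ satisfying \eqref{Psi}. Let $\Omega_h$ be the component of $\Psi_h^{-1}(\Omega)$ containing $g(\cM)$. For $F\in\mathcal{B}$, we have $F\circ\Psi_h=\widetilde{F}$ on $g(\cM)$, and hence on $\Omega_h$. Since $\widetilde{F}\in\mathcal{B}$, it follows that
\[
c(\Psi_h(x);d\Psi_h(v))\leq c(x;v)\qquad\forall\,x\in\Omega_h.
\]

Suppose that a smooth path in $\Omega$ starting in $\Omega_h$ has a first point $x$ outside $\Omega_h$. The image under $\Psi_h$ of the part before $x$ has finite length. By completeness $\Psi_h(x)\in\Omega$, so $x\in\Omega_h$, which is a contradiction. Thus $\Omega_h=\Omega$.

The remaining assertions hold on $g(\cM)$ by \eqref{Psi}. They extend to $\Omega$ by Vitali's theorem and the identity theorem.
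\end{proof}

\subsection{Continuation of the model}

\begin{proof}[Proof of Theorem \ref{uniformization}]
Let $\pi$ be the map $\Psi_h$ for the identity element of $P$. It is a holomorphic retraction, so $L=\pi(\Omega)$ is a closed connected complex submanifold of $\Omega$ \cite{Cartan}. By \eqref{Psi}, $L$ has dimension $r$ and $\zeta\mapsto g(1,0,\zeta)$ identifies $B$ with an open subset of $L$. Define
\[
\Theta:P\times L\to\Omega,\qquad\Theta(h,t)=\Psi_h(t).
\]
This map is continuous and holomorphic in $t$. It satisfies $\pi(\Theta(h,t))=t$, and on $P\times B$ it coincides with $g$ under \eqref{trivialization}.

The map $\Theta$ is proper. Indeed, if $\Theta(h_j,t_j)$ converges in $\Omega$, then $t_j=\pi(\Theta(h_j,t_j))$ converges in $L$. Holomorphic self-maps do not increase $d$, so
\[
d(\Theta(h_j,0),\Theta(h_j,t_j))\leq d(0,t_j),
\]
where $0$ is the center of $B\subset L$. Thus $\Theta(h_j,0)=g(h_j(o))$ is $d$-bounded, and $h_j$ is bounded by \eqref{proper orbit}.

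Next we extend $\bS$. For $t\in L$, let $\Lambda_t$ be the space of $X\in\C\mathfrak{p}$ that annihilate the $N$ components of $\Theta(\cdot,t)$ in the sense of distributions. With $dh$ a right Haar measure, it is defined by the equations
\[
\int_P(X\chi)(h)\,\Theta(h,t)\,dh=0\qquad\forall\,\chi\in C_c^\infty(P),
\]
which are linear in $X$ and holomorphic in $t$. For $t\in B$, we have $\Lambda_t=\Lambda(\bS(t))$ because $g$ is a holomorphic embedding. So all minors of size $s+2$ of this system vanish on $B$, and hence on $L$. Thus $\dim\Lambda_t\geq s+1$ for every $t$.

On the other hand, $\Lambda_t$ contains no nonzero real vector $X$. Otherwise $\Theta(\cdot,t)$ would be constant on the one-parameter subgroup generated by $X$, contradicting properness. So $\Lambda_t\cap\overline{\Lambda_t}=0$. It follows that $\dim\Lambda_t=s+1$ everywhere and that $t\mapsto\Lambda_t$ is a holomorphic map into a Grassmannian.

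Let $L^\circ\supset B$ be the set where $\Lambda_t$ is complementary to $\mathrm{span}\{\partial_u,\partial_{a_1},\dots,\partial_{a_s}\}$. It is the complement of a proper analytic subset, so it is connected and dense. By the identity theorem, $\Lambda_t=\Lambda(\bS(t))$ on $L^\circ$ for a symmetric holomorphic extension of $\bS$. The absence of real vectors gives $\|\bS(t)\|\neq1$, so $\|\bS\|<1$ on $L^\circ$. A limit of spaces \eqref{Lambda} with bounded $\bS$ is again of this form, and hence $L^\circ=L$. We have obtained $\bS:L\to\mathfrak{D}_s$.

Now regard $\Theta$ as a map $\cM(L,\bS)\to\Omega$ by \eqref{trivialization}. It is continuous and is annihilated, as a distribution, by the sections of $\Lambda(\bS(t))\oplus T^{0,1}L$. So it is holomorphic. Each of its fibers is a compact analytic subset of a domain in $\C^{1+s}\times\{t\}$, and hence is finite. A proper finite holomorphic map between connected manifolds of the same dimension is a branched covering.

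If $\Theta(h,t)$ lies in the open set $g(\cM)$, then $t=\pi(\Theta(h,t))\in B$. Over $B$ the map $\Theta$ equals $g$, which is injective. The covering therefore has one sheet, and $\Theta$ is biholomorphic.
\end{proof}

\section{Infinitesimal symmetry algebras of model domains}\label{sec symmetries}

We now prove Theorem \ref{splitting}. By H. Cartan's theorem, $G$ is a Lie group acting properly on $\Omega$. If a discrete subgroup acts cocompactly on $\Omega$, then it is a cocompact lattice in $G$, so $G$ is unimodular.

Identify $\Omega$ with $\cM(L,\bS)$. If $s=0$, this is the product of a half-plane and $L$, the model is $\Re(w)=0$, and the theorem holds. For the rest of this section we assume that $s\geq1$ and that $G$ is unimodular. Let $\g$ be the real Lie algebra of complete holomorphic vector fields on $\Omega$, and let $\kappa$ be its Killing form. The algebra $\g$ contains
\[
E=2w\partial_w+\sum_jz_j\partial_{z_j}\qquad\mbox{and}\qquad e_-=i\partial_w.
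\]

\subsection{The grading}

Write $\g_j=\{X\in\g\,|\,[E,X]=jX\}$, and let $\Sigma$ be the hypersurface $\Re(w)=Q_{\bS(t)}(z)$ in $\C^{1+s}\times L$.

\begin{lemma}\label{grading}
The fields in $\g$ extend holomorphically to $\C^{1+s}\times L$ and are tangent to $\Sigma$. Moreover:
\begin{enumerate}
\item $\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\cdots$, and $\g_{-2}\oplus\g_{-1}$ is the Lie algebra of $H$.
\item If $X\in\g$ commutes with $\g_{-1}$ and vanishes on $\{w=0,z=0\}$, then $X=0$. The vanishing condition holds for all $X\in\g_j$ with $j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $[E,e_-]=-2e_-$ and $\g$ is finite-dimensional, $\ad e_-$ is nilpotent. So every $X\in\g$ is polynomial in $w$, and therefore extends. It is tangent to $\Sigma$ because no trajectory leaves $\Omega$ in finite time. Expand $X$ in $(w,z)$ into homogeneous fields $X_j$ of weights $j\geq-2$. If $X_j\neq0$, then $j$ is a root of the minimal polynomial of $\ad E$. So the sum is finite, and each $X_j$ lies in $\g$ by interpolation.

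A field $f(t)\partial_w$ is tangent to $\Sigma$ only if $\Re(f)=0$, so $\g_{-2}=\R e_-$. A field of weight $-1$ has the form $m(t)^Tz\,\partial_w+\sum\ell_j(t)\partial_{z_j}$. Write $\ell=a-\bS\overline{a}$ with $a=a(t)$. By \eqref{gradient}, tangency means $m=2\overline{a}$. Then both $\overline{a}$ and $a=\ell+\bS\overline{a}$ are holomorphic, so $a$ is constant. This proves (1).

The space $\g_{-1}$ generates the Lie algebra of $H$. So a field as in (2) vanishes on the $H$-orbit of $\{w=0,z=0\}$, which is $\Sigma$, and hence vanishes identically. All coefficients of a field of positive weight have positive weighted degree in $(w,z)$.
\end{proof}

Let $x=(1,0,t)$ with $t\in L$. For a field in $\g_1$, the components along $\partial_w$ and $L$ have odd weighted degree, so they vanish at $x$. Evaluation at $x$ maps $\g_{-1}$ bijectively onto the span of the $\partial_{z_j}$. Therefore
\[
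V_x=\{X\in\g_{-1}\oplus\g_1\,|\,X(x)=0\}
\]
projects isomorphically onto $\g_1$. Since stabilizers are compact, $\ad X$ is semisimple with imaginary eigenvalues whenever $X(x)=0$. For such $X$, we have $\kappa(X,X)<0$ unless $X$ is central.

\begin{lemma}\label{simple}
For $j\neq0$, the form $\kappa$ pairs $\g_j$ and $\g_{-j}$ perfectly. The subalgebra $\fs$ generated by the $\g_j$ with $j\neq0$ is a simple ideal of $\g$.
\end{lemma}

\begin{proof}
We have $\kappa(\g_i,\g_j)=0$ unless $i+j=0$. A nonzero element $X_{-1}+X_1$ of $V_x$ does not commute with $E$, so $\kappa(X_{-1},X_1)<0$. Thus the kernel of $\kappa$, which is a graded ideal, has no component of weight $1$. By Lemma \ref{grading}(2) and induction, it has no component of positive weight. So $\g_j$ injects into $\g_{-j}^*$ for $j>0$. Unimodularity gives
\[
0=\tr\ad E=\sum_{j>0}j(\dim\g_j-\dim\g_{-j}),
\]
and the first assertion follows.

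The subalgebra $\fs$ is normalized by $\g_0$, so it is an ideal. Any ideal of $\g$ contained in $\g_0$ commutes with the generators of $\fs$. The radical of $\g$ is such an ideal, because it is graded and orthogonal to $[\g,\g]$. So $\fs$ is reductive with center in $\g_0$. Its derived algebra is graded and thus contains all the generators, so $\fs$ is semisimple.

Each simple ideal of $\fs$ is a graded ideal of $\g$ that is not contained in $\g_0$, and $\ad E$ has trace zero on it. So it meets the Heisenberg algebra $\g_{-2}\oplus\g_{-1}$ nontrivially, and hence contains $e_-$. There is therefore only one simple ideal.
\end{proof}

In particular, $\g_j=0$ for $j>2$, and $\g_2$ is spanned by a single field $e_+$.

\begin{lemma}\label{sl2}
The fields $e_-$, $E$, and $e_+$ span a subalgebra $\mathfrak{a}\cong\mathfrak{sl}(2,\R)$ of $\fs$. Some nonzero $Y\in\mathfrak{a}$ vanishes at all points $(1,0,t)$.
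\end{lemma}

\begin{proof}
Along $\{z=0\}$, we have $e_+=\alpha(t)w^2\partial_w+w\beta$ for a holomorphic vector field $\beta$ on $L$. Tangency to $\Sigma$ gives $\alpha=i\alpha_0$ with $\alpha_0$ a real constant. The field $Y=e_+-\alpha_0e_-$ is tangent to the closed submanifold $\{w=1,z=0\}\cong L$ and equals $\beta$ there, so $\beta$ is complete. The field $[e_-,e_+]\in\g_0$ projects to $i\beta$ on $L$, so $i\beta$ is complete too. Since $L$ embeds in a bounded domain, Liouville's theorem gives $\beta=0$. Thus $Y$ vanishes as claimed.

For $Z\in\g_0$, define $\chi(Z)$ by $[Z,e_-]=\chi(Z)e_-$. As a derivation of the Heisenberg algebra, $\ad Z$ has trace $s\chi(Z)$ on $\g_{-1}$. By duality, its traces on $\g_1$ and $\g_2$ are $-s\chi(Z)$ and $-\chi(Z)$. So
\[
\kappa(E,Z)=-(2s+4)\chi(Z)\qquad\mbox{and}\qquad\kappa([e_-,e_+],Z)=\kappa(e_-,e_+)\chi(Z).
\]
For a suitable real $b\neq0$, the field $E-b[e_-,e_+]$ therefore lies in the kernel of $\kappa$. This kernel is an ideal contained in $\g_0$, so it commutes with $\g_{-1}$. The field also vanishes on $\{w=0,z=0\}$ because $\beta=0$. By Lemma \ref{grading}(2), $E=b[e_-,e_+]$.
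\end{proof}

\subsection{The symmetric factor}

For $x\in\Omega$, let $\fs_x=\{X\in\fs\,|\,X(x)=0\}$.

\begin{lemma}\label{isotropy}
For every $x\in\Omega$, the algebra $\fs_x$ is the fixed algebra of a Cartan involution of $\fs$.
\end{lemma}

\begin{proof}
The Lie algebra of $P$ lies in $\fs$, so we may assume that $x=(1,0,t)$. The identity component of the stabilizer of $x$ in $G$ is compact. Its action on the ideal $\fs$ therefore commutes with a Cartan involution, whose fixed algebra $\fk$ contains $\fs_x$.

Let $\mathfrak{h}=\fs\cap\ker\chi\subset\g_0$. It commutes with $\mathfrak{a}$, and the parts of $\fs$ of even and odd weight are $\mathfrak{a}\oplus\mathfrak{h}$ and $\g_{-1}\oplus\g_1$. The element $Y\in\fs_x$ is elliptic in $\mathfrak{a}$. So its one-parameter group in $\mathrm{SL}(2,\R)$ contains $-\Id$, which acts in weight $j$ by $(-1)^j$. Hence $\fk$ is the sum of its even and odd parts.

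The odd part contains $V_x$ and meets the isotropic space $\g_{-1}$ trivially, so it equals $V_x$. The even part projects onto a subalgebra of $\mathfrak{a}$ that contains $Y$ and consists of elliptic elements. This subalgebra is $\R Y$. We obtain the orthogonal decomposition
\[
\fk=V_x\oplus\R Y\oplus(\fk\cap\mathfrak{h}).
\]

Let $Z\in\fk$ be orthogonal to $\fs_x$. Then $Z\in\fk\cap\mathfrak{h}$. For $X,X'\in V_x$, we have $[Z,X]\in V_x$ and
\[
\kappa([Z,X],X')=\kappa(Z,[X,X'])=0.
\]
So $Z$ commutes with $V_x$. Having weight $0$, it commutes with $\g_1$, and by duality with $\g_{-1}$. It also commutes with $\g_{\pm2}$. Thus $Z$ is central in $\fs$, and $Z=0$. This shows that $\fs_x=\fk$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting}]
Let $G_1\subset G$ be the connected subgroup with Lie algebra $\fs$. Let $K\subset G_1$ be the connected subgroup whose Lie algebra $\fk$ is one of the $\fs_x$. The irreducible symmetric space $D=G_1/K$ parametrizes the Cartan involutions of $\fs$ \cite{Helgason}. By Lemma \ref{isotropy}, $x\mapsto\fs_x$ defines a smooth equivariant map $\Omega\to D$, which is therefore a submersion. Its fiber $\Omega'$ over the base point is the fixed point set of $K$. So
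\[
D\times\Omega'\to\Omega,\qquad(\gamma K,x)\mapsto\gamma(x)
\]
is a diffeomorphism, and $\Omega'$ is connected.

At $x\in\Omega'$, the group $K$ acts complex linearly on $T_x\Omega=T_x(G_1x)\oplus T_x\Omega'$. The second summand is the space of fixed vectors, and the first is spanned by $\fk\cdot T_x\Omega$. Both are therefore complex subspaces. Thus $\Omega'$ is a complex submanifold, and each orbit $G_1x$ induces an invariant complex structure on $D$. So $D$ is an irreducible Hermitian symmetric space of noncompact type. It has exactly two invariant complex structures, so the induced one does not depend on $x\in\Omega'$. The diffeomorphism is holomorphic in each variable, and hence biholomorphic.

It remains to identify the model. A partial Cayley transform \cite{WK} realizes $D$ as a domain
\[
D'=\{(w',z',t')\in\C\times\C^{s'}\times D_1\,|\,\Re(w')>Q'(z',t')\}
\]
over a maximal boundary component $D_1$. The hypersurface $\Re(w')=Q'$ corresponds to an open subset of $\partial_1D$, and $i\partial_{w'}$ spans the root space of a highest restricted root. The line $\g_{-2}$ is also such a root space, since it is a one-dimensional extreme eigenspace of $\ad E$ and $E\in\fs$. All such root spaces are conjugate under $G_1$.

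Hence there is a biholomorphism $\cM(L,\bS)\to D'\times\Omega'$ carrying $\partial_w$ to $b\,\partial_{w'}$ for a real $b\neq0$. The function $w'-bw$ and all the other components of this map are independent of $w$. So the map extends holomorphically to $\C^{1+s}\times L$, and its inverse extends in the same way. The extension is biholomorphic and carries $\Sigma$ onto $\{\Re(w')=Q'\}\times\Omega'$. The model at $p$ is an open subset of $\Sigma$.
\end{proof}

\section{Finitely nondegenerate boundary points}\label{sec products}

Let $M=\{\rho=0\}$ be a smooth hypersurface in $\C^N$ with coordinates $x_1,\dots,x_N$. Consider the row vector $\eta=(\rho_{x_1},\dots,\rho_{x_N})$ on $M$ and a local frame $\overline{Z}_1,\dots,\overline{Z}_{N-1}$ of $T^{0,1}M$. For $J=(j_1,\dots,j_l)$, write $\overline{Z}^J=\overline{Z}_{j_1}\cdots\overline{Z}_{j_l}$ and $|J|=l$, and set
\[
\mathcal{F}_l(q)=\mathrm{span}\left\{\overline{Z}^J\eta(q)\,\middle|\,|J|\leq l\right\}.
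\]
The hypersurface is \emph{$k$-nondegenerate} at $q$ if $k$ is the least integer with $\mathcal{F}_k(q)=\C^N$; see \cite[Section 11.1]{BER}. Finite nondegeneracy is an open condition. The next result does not involve automorphisms.

\begin{proposition}\label{no product}
Let $\Omega\subset\C^N$ be a bounded pseudoconvex domain with a smooth, finitely nondegenerate boundary point $p$. Then $\Omega$ is not biholomorphic to a product of two manifolds of positive dimension.
\end{proposition}

\begin{proof}
After moving $p$, we may assume that the Levi form and all the $\mathcal{F}_l$ have constant rank on a neighborhood $M$ of $p$ in $\partial\Omega$. Suppose that $\Omega\cong\Omega_1\times\Omega_2$ with $0<m=\dim\Omega_1<N$. For $x\in\Omega$, let $R_x:\Omega\to\Omega$ be the projection onto the copy of $\Omega_1$ through $x$, and let $\Pi(x)$ be its differential at $x$. Then $\Pi$ is a holomorphic $N\times N$ matrix with $\Pi^2=\Pi$ and $\tr\Pi=m$. Cauchy's estimates give $\|\Pi(x)\|\leq C/\mathrm{dist}(x,\partial\Omega)$.

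Let $\nu$ be the inner normal at $p$. By this growth bound, the functions $q\mapsto\Pi(q+\epsilon\nu)$ converge as $\epsilon\to0$ to a matrix $\Pi_0$ of CR distributions on $M$, and $\Pi_0$ determines $\Pi$ \cite[Section 7.2]{BER}.

Take $q\in M$, a unit vector $v\in T_q^{1,0}M$, and $x=q+\epsilon\nu$. The positive constants below do not depend on these choices. For small $c_1$, the map
\[
\psi(\tau)=R_x(x+c_1\sqrt{\epsilon}\,\tau v)
\]
is defined on the unit disc, and $\psi(0)=x$. Since $\Omega$ is bounded, $|\psi'(0)|\leq C$ and $\psi(\tau)\in U$ for $|\tau|<c_2$, with $U$ as in Proposition \ref{coordinates}. The function $w_q\circ\psi$ has positive real part on this smaller disc, so
\[
|(w_q\circ\psi)'(0)|\leq C\,\Re(w_q(x))\leq C'\epsilon.
\]
Since $dw_q(x)=2\eta(q)+O(\epsilon)$ and $\psi'(0)=c_1\sqrt{\epsilon}\,\Pi(x)v$, we obtain
\[
|\eta(q)\,\Pi(q+\epsilon\nu)\,v|\leq C''\sqrt{\epsilon}.
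\]

Thus $\eta\Pi_0$ annihilates all smooth sections of $T^{1,0}M=\ker\eta$. So $\eta\Pi_0=\mu\eta$ for a scalar distribution $\mu$. Because $\Pi_0$ is CR, differentiation gives
\begin{equation}\label{triangular}
(\overline{Z}^J\eta)\,\Pi_0=\mu\,\overline{Z}^J\eta+\sum_{|I|<|J|}\mu_{J,I}\,\overline{Z}^I\eta,
\end{equation}
where each $\mu_{J,I}$ is a sum of derivatives of $\mu$ of positive order.

Near $p$, choose a frame of row vectors of the form $\overline{Z}^J\eta$ that is adapted to the flag $\mathcal{F}_0\subset\dots\subset\mathcal{F}_k=\C^N$. By \eqref{triangular}, $\Pi_0$ is triangular in this frame with all diagonal entries equal to $\mu$. Taking traces gives $\mu=m/N$. Then all $\mu_{J,I}$ vanish, so $\Pi_0=\frac mN\Id$, and hence $\Pi=\frac mN\Id$. This contradicts $\Pi^2=\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Near the given point there are smooth points of locally constant Levi rank. Theorem \ref{splitting} gives $\Omega\cong D\times\Omega'$ with $D$ an irreducible bounded symmetric domain of positive dimension. By Proposition \ref{no product}, $\Omega'$ is a point.
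\end{proof}

\begin{corollary}
For $k\geq3$, no open set of smooth boundary points of a bounded domain with a compact quotient is everywhere $k$-nondegenerate.
\end{corollary}

\begin{proof}
Otherwise, choose a point $p$ of locally constant Levi rank in that set. By Theorem \ref{splitting} and Proposition \ref{no product}, the model at $p$ is locally equivalent to some $\partial_1D$. So it satisfies $\mathcal{F}_2(0)=\C^N$ by \cite{KZ}. The functions $\lambda^{-2}\rho\circ\delta_\lambda$ converge smoothly to the model's defining function, so $\mathcal{F}_2(p)=\C^N$ for $\partial\Omega$ as well. This is a contradiction.
\end{proof}

\begin{remark}
Cocompactness of $\Aut(\Omega)$ alone does not suffice in Theorems \ref{main theorem} and \ref{splitting}. The tube over the affinely homogeneous convex domain
\[
\{x\in\R^4\,|\,x_3>0,\ x_0>x_1^2/x_3+x_2^2\}
\]
is Piatetski-Shapiro's nonsymmetric homogeneous domain \cite{PS}. It has a bounded realization whose boundary contains the $2$-nondegenerate model of Type IV.A in \cite{GS}. In the notation of Theorem \ref{uniformization}, it is the model domain over the unit disc with $\bS(\zeta)=\mathrm{diag}(\zeta,0)$.
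\end{remark}

\end{document}
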